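\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\re{\operatorname{Re}}
\newtheorem*{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title[A negative answer to Denjoy's question]{A negative answer to Denjoy's question on asymptotic functions and a sharp bound for their number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An entire function of order $\rho$ has at most $2\rho$ finite asymptotic values. A question going back to Denjoy asks whether the same bound holds for asymptotic functions of order less than $1/2$. Fenton proved that it does when their order is less than $1/4$. We show that the answer is negative: for every $\rho>1/2$, some entire function of order $\rho$ has infinitely many asymptotic functions of order less than $1/2$. We also prove the bound for asymptotic functions of order at most $1/3$, show that $1/3$ cannot be increased, and find the exact maximal number of asymptotic functions along disjoint paths.
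\end{abstract}

\maketitle

\section{Introduction}

The Denjoy--Carleman--Ahlfors theorem \cite{Ah,Ca} says that a nonconstant entire function $f$ with $n\ge1$ distinct finite asymptotic values satisfies
\begin{equation}\label{DCA}
\liminf_{r\to\infty} r^{-n/2}\log M(r,f)>0,
\end{equation}
where $M(r,f)=\max_{|z|=r}|f(z)|$. The \emph{order} $\rho$ and the \emph{lower order} $\mu$ of $f$ are the upper and lower limits of $\log\log M(r,f)/\log r$, so $n\le2\mu\le2\rho$. The theorem is a count of angles. Between two neighbouring asymptotic paths $f$ is unbounded, this takes an average opening of at least $\pi/\rho$, and only $2\pi$ is available.

Our subject is what happens to this count when the constants are replaced by entire functions of slow growth.

\begin{definition}
An entire function $a$ is an \emph{asymptotic function} of $f$ if $f(z)-a(z)\to0$ along some path tending to $\infty$.
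\end{definition}

By Wiman's theorem, a nonconstant entire function of order less than $1/2$ is unbounded on every path to $\infty$. Hence a path carries at most one asymptotic function of order less than $1/2$, and a function with two of them has order at least $1/2$. At order $1/2$ this fails, as the multiples of $\sin\sqrt z/\sqrt z$ on the positive axis show. This explains the restriction in the following question, which goes back to Denjoy \cite{De} and is Problem~2.3 in Hayman's collection \cite{HL}.

\medskip\noindent{\bf Denjoy's Problem.}
Does an entire function of order $\rho\ge1/2$ have at most $2\rho$ distinct asymptotic functions of order less than $1/2$?
\medskip

Denjoy obtained the bound when the paths are rays and the asymptotic functions have order less than $1/(2+\rho^{-1})$. For arbitrary paths, Somorjai \cite{So} obtained it for order less than $1/30$, and Fenton \cite{Fe} proved \eqref{DCA} for order less than $1/4$. Hinkkanen and Rossi \cite{HR} and Hinkkanen, Miles and Rossi \cite{HMR} gave positive results under additional hypotheses on $f$ and the paths. The last paper records the problem as open. It also constructs functions of order $n$ with $n$ prescribed asymptotic functions.

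In Section~\ref{S:ex} we answer the question in the negative.

\begin{theorem}\label{T:ex}
Let $\rho>1/2$, and let $\lambda_1,\lambda_2,\dots$ be a finite or infinite sequence in $(0,1/2)$ with
\begin{equation}\label{budget}
\frac1\rho+\sum_k\Bigl(\frac1{\lambda_k}-2\Bigr)\le2.
\end{equation}
There is an entire function of order and lower order $\rho$ with distinct asymptotic functions $a_0=0,a_1,a_2,\dots$ along distinct rays, where $a_k$ has order at most $\max\{\lambda_1,\dots,\lambda_k\}$.
\end{theorem}

For example, a function of order $2/3$ can have two asymptotic functions of order at most $2/5$. Taking $1/\lambda_k-2=2^{-k}(2-1/\rho)$ gives, for every $\rho>1/2$, infinitely many asymptotic functions of order less than $1/2$.

In Section~\ref{S:bound} we show how much of the bound survives.

\begin{theorem}\label{T:bound}
Let $f$ be an entire function of lower order $\mu$ with $n\ge2$ distinct asymptotic functions of order at most $\lambda$, where $0<\lambda<1/2$.

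\textup{(a)} If the paths can be chosen pairwise disjoint, then
\[
\frac1\mu+(n-1)\min\Bigl\{\frac1\mu,\ \frac1\lambda-2\Bigr\}\le2.
\]

\textup{(b)} For arbitrary paths,
\[
\frac1\mu+(n-1)\min\Bigl\{\frac1\mu,\ \frac2n\Bigl(\frac1\lambda-2\Bigr)\Bigr\}\le2.
\]
In particular, $n\le2\mu$ if $\lambda\le1/3$. If $\lambda<1/3$, then \eqref{DCA} holds.
\end{theorem}

For $1/3<\lambda<1/2$, Theorem~\ref{T:ex} gives a function of order $1/(4-1/\lambda)<1$ with two asymptotic functions of order at most $\lambda$. So the correct threshold in Denjoy's problem is exactly $1/3$.

Part (a) is sharp for all values of the parameters. For $\rho\ge1/2$, the largest number of asymptotic functions of order at most $\lambda$ that a function of order at most $\rho$ can have along disjoint paths is
\[
N=1+\left\lfloor\frac{2-1/\rho}{\min\{1/\rho,\ 1/\lambda-2\}}\right\rfloor .
\]
Indeed, suppose that $N\ge2$. If the minimum is $1/\lambda-2$, Theorem~\ref{T:ex} supplies an example. If it is $1/\rho$, then $N=\lfloor2\rho\rfloor$, and the classical function $\int_0^z t^{-N/2}\sin t^{N/2}\,dt$ does. Parts (a) and (b) coincide for $n=2$. We do not know whether (a) remains true for intersecting paths when $n\ge3$.

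\section{Counterexample}\label{S:ex}

The construction resembles one of Benjamini, Merenkov and Schramm \cite{BMS}, who refuted another counting principle, Nevanlinna's proposed criterion for conformal type. Their surface is modelled on a tree with one end. The single route to infinity decides the type. The count is decided by the side branches, which are adjusted by a free parameter without affecting the type.

A similar separation appears here. One sector, of opening $\pi/\rho$, will decide the order of $f$. All the asymptotic functions will come from side sectors in which $f$ has order less than $1/2$, and a free parameter will make these as narrow as we like. This is possible because most of the angle that a side sector needs can be placed on the universal cover of the exterior of a disc, which is also the flat piece in the second example of \cite{BMS}. No theorem of that paper is needed.

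We use the Mittag-Leffler functions, indexed here by their order:
\[
E_\sigma(z)=\sum_{k\ge0}\frac{z^k}{\Gamma(1+k/\sigma)},\qquad\sigma>0.
\]
Their classical asymptotics \cite[\S18.1]{EMOT} give, uniformly in $r$ and $\theta$,
\begin{equation}\label{ML}
E_\sigma(re^{i\theta})=\sigma\sum\exp\bigl(r^\sigma e^{i\sigma\theta'}\bigr)+O(1),
\end{equation}
where the sum is over all $\theta'\equiv\theta\pmod{2\pi}$ with $|\theta'|\le\pi/(2\sigma)$. Put $\beta=\pi/(2\rho)<\pi$. Then $E_\rho$ is bounded for $\beta\le\theta\le2\pi-\beta$. It is positive on $[0,\infty)$, and $|E_\rho(z)|\le E_\rho(r)\sim\rho\exp r^\rho$ for $|z|=r$.

We first build one side sector. Let $0<\lambda<1/2$ and $w=\pi/\lambda-2\pi$, and suppose that $\beta\le\alpha<\alpha+w\le2\pi-\beta$. Set $\phi=\alpha+w/2-\pi$ and
\[
d(z)=E_\lambda(e^{-i\phi}z),\qquad g(r,\theta)=\lambda\exp\bigl(r^\lambda e^{i\lambda(\theta-\phi)}\bigr).
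\]
By \eqref{ML}, up to a bounded error $d(re^{i\theta})$ is the sum of $g(r,\theta')$ over the $\theta'\equiv\theta$ in $[\alpha-2\pi,\alpha+w]$. This interval covers the directions in $[\alpha,\alpha+w]$ twice and all others once. Regard $g$ as a holomorphic function on $\C\setminus[0,\infty)$ by taking $0<\theta<2\pi$. Then
\begin{equation}\label{step}
d-g=O(1)\quad(0<\theta\le\alpha),\qquad g=O(1)\quad(\alpha+w\le\theta<2\pi).
\end{equation}
The second estimate holds because $\pi/2\le\lambda(\theta-\phi)\le3\pi/2$ in that range. Thus $d-g$ passes from $0$ to $d$ across a sector of opening $w$, and $w\to0$ as $\lambda\to1/2$.

The function $d-g$ has a jump across the positive axis. We remove it by the usual weighted Cauchy integral. Put
\[
q(t)=\frac{g(t,0)-g(t,2\pi)}{E_\rho(t)}\quad(t\ge0),\qquad q(t)=0\quad(t<0).
\]
Near $0$ the function $q$ is H\"older continuous with exponent $\lambda$. Since $\lambda<\rho$, both $q$ and $q'$ decay faster than any power as $t\to\infty$. So $q$ is integrable and uniformly H\"older continuous on $\R$. Its Cauchy integral is therefore bounded, and has continuous boundary values from above and below whose difference is $q$. Consequently
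\[
F(z)=d(z)-g(z)+\frac{E_\rho(z)}{2\pi i}\int_0^\infty\frac{q(t)\,dt}{t-z}
\]
extends continuously across $[0,\infty)$, and so is entire. By \eqref{step} and the properties of $E_\rho$, there is a constant $C$ such that
\begin{equation}\label{block}
\begin{aligned}
|F|&\le C\exp r^\rho&&\text{everywhere},\\
|F|&\le C&&\text{for }\beta\le\theta\le\alpha,\\
|F-d|&\le C&&\text{for }\alpha+w\le\theta\le2\pi-\beta.
\end{aligned}
\end{equation}

We now place such sectors side by side. With the data of Theorem~\ref{T:ex}, let
\[
w_k=\pi/\lambda_k-2\pi,\qquad\theta_0=\beta,\qquad\theta_k=\theta_{k-1}+w_k.
\]
Condition \eqref{budget} says precisely that $\theta_k\le2\pi-\beta$ for all $k$. Let $d_k,F_k,C_k$ be given by the construction above with $\lambda=\lambda_k$ and $\alpha=\theta_{k-1}$.

Choose numbers $0<c_k\le2^{-k}/C_k$ one after another, so that $b_k=c_1d_1+\dots+c_kd_k$ differs from each of $b_0=0,b_1,\dots,b_{k-1}$ by a nonconstant function. Since $d_k$ is nonconstant, only finitely many values of $c_k$ are excluded. Set
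\[
\Phi=\frac2\rho E_\rho+\sum_kc_kF_k.
\]
The series converges locally uniformly, and its sum has modulus at most $\exp r^\rho$. Hence $M(r,\Phi)$ is comparable to $\exp r^\rho$ for large $r$.

On the ray $\theta=\theta_k$, \eqref{block} gives $|F_l-d_l|\le C_l$ for $l\le k$ and $|F_l|\le C_l$ for $l>k$. So $\Phi-b_k$ is bounded on this ray. Finally, put
\[
f(z)=\frac{\Phi(z)-\Phi(0)}z,\qquad a_k(z)=\frac{b_k(z)-b_k(0)}z.
\]
Then $f$ has order and lower order $\rho$. The functions $a_k$ are distinct, $a_k$ has order at most $\max\{\lambda_1,\dots,\lambda_k\}$, and $f-a_k=O(1/r)$ on the ray $\theta=\theta_k$. This proves Theorem~\ref{T:ex}.

\section{A sharp bound}\label{S:bound}

We now prove Theorem~\ref{T:bound}, by showing that a side sector can never be narrower on average than those above. We may assume that $\mu<\infty$. Fix $\kappa\in(\lambda,1/2)$. It suffices to prove both inequalities with $\kappa$ in place of $\lambda$.

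Let $a_1,\dots,a_n$ be the asymptotic functions, let $\gamma_1,\dots,\gamma_n$ be their paths, and put $x_j=f-a_j$. By a small perturbation and erasure of loops we make each path simple and locally polygonal, keeping disjoint paths disjoint. After discarding initial pieces and rescaling $z$, we may assume that:
\begin{enumerate}
\item each $\gamma_j$ starts on the unit circle and otherwise lies outside it;
\item $|x_j|<1$ on $\gamma_j$;
\item $\gamma_j\cap\gamma_k=\emptyset$ whenever $j\ne k$ and $a_j-a_k$ is constant.
\end{enumerate}

The half-plane $H=\{\re\zeta>0\}$ covers $\{|z|>1\}$ by $z=e^\zeta$, and we regard functions of $z$ as periodic functions of $\zeta$. Each lift of a path $\gamma_j$ divides $H$ into a part \emph{above} it and a part \emph{below} it.

For $X\subset H$, let $\theta_X(t)$ be the length of $X\cap\{\re\zeta=t\}$. For $X\subset\{|z|>1\}$, let it be the angular measure of $X\cap\{|z|=e^t\}$. Fix $t_\nu\to\infty$ with $t_\nu^{-1}\log\log M(e^{t_\nu},f)\to\mu$, and define the \emph{width}
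\[
W(X)=\liminf_{\nu\to\infty}\frac1{t_\nu}\int_0^{t_\nu}\theta_X(t)\,dt.
\]
Bounded sets do not affect $W$, and the widths of disjoint subsets of $\{|z|>1\}$ add up to at most $2\pi$.

We use Carleman's estimate of harmonic measure in the following form. Let $\Omega\subset H$ be an open set bounded by locally finitely many analytic arcs. Suppose that $\theta_\Omega\le4\pi$ and that each $\Omega_t=\Omega\cap\{\re\zeta<t\}$ is bounded. Let $\omega(\zeta,t)$ be the harmonic measure at $\zeta$, in $\Omega_t$, of the part of the boundary on the line $\re\zeta=t$. Then
\begin{equation}\label{carl}
\omega(\zeta,t)\le4\exp\Bigl(-\pi\int_{s+1}^{t-1}\frac{d\tau}{\theta_\Omega(\tau)}\Bigr),\qquad\re\zeta\le s\le t-2.
\end{equation}
To obtain this form, extend $\omega(\cdot,t)$ by zero and put $h(\tau)=\int\omega(\tau+iy,t)^2\,dy$. Carleman's differential inequality (\cite{Ca}, \cite[Appendix G]{GM}) says that $h$ is convex and that
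\[
h'(\tau_2)\ge h'(\tau_1)\exp\Bigl(2\pi\int_{\tau_1}^{\tau_2}\frac{d\tau}{\theta_\Omega(\tau)}\Bigr),\qquad\tau_1<\tau_2<t.
\]
Since $2\pi/\theta_\Omega\ge1/2$, this gives $h(s+1)\le2h'(s+1)$. Also $h'(t-1)\le4\pi$ by convexity, and $\omega(\zeta,t)^2\le\frac2\pi h(s+1)$ by the mean value inequality. Together these give \eqref{carl}.

Call a component of $\{|z|>1\}\setminus\bigcup_j\gamma_j$ a \emph{gap}. The first step is a standard Phragm\'en--Lindel\"of alternative. A gap $G$ avoids $\gamma_1$, so it lifts univalently to a domain $\Omega\subset H$ with $\theta_\Omega=\theta_G\le2\pi$. On the paths and on the unit circle we have $\log^+|f|\le C|z|^\kappa$.

Let $\zeta\in\Omega$, $s=\re\zeta$ and $t\ge s+2$. In $\Omega_t$, the harmonic measure at $\zeta$ of the boundary points with real part at least $\tau\in[s+2,t]$ is at most $\omega(\zeta,\tau)\le4e^{-(\tau-s-2)/2}$. Since $\kappa<1/2$, integrating the boundary values gives
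\[
\log|f(e^\zeta)|\le Ke^{\kappa s}+\omega(\zeta,t)\log^+M(e^t,f),
\]
with a constant $K\ge C$ independent of $G$, $\zeta$ and $t$.

Call $G$ \emph{active} if $\log|f(z)|>K|z|^\kappa$ at some point of $G$. Apply the last inequality at such a point. It shows that an active gap is unbounded, and that for some $c,t_0>0$ and all large $t$,
\begin{equation}\label{active}
\log M(e^t,f)\ge c\exp\Bigl(\pi\int_{t_0}^{t-1}\frac{d\tau}{\theta_G(\tau)}\Bigr).
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{wide}
W(G)\ge\pi/\mu\qquad\text{for every active gap }G.
\end{equation}
Hence the number $p$ of active gaps is finite. Moreover $p\ge1$, for otherwise $f$ would have order at most $\kappa$, and Wiman's theorem would give $a_1=f=a_2$.

It remains to estimate the space between two paths that are not separated by an active gap. In Section~\ref{S:ex} this space was the overlap of a sector of opening $2\pi+w$ with itself, and we shall reconstruct that sector. It will consist of three pieces, carrying the functions $x_j$, $x_j-x_k$ and $-x_k$. These agree along the seams only up to bounded errors, and the next lemma absorbs the errors.

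\begin{lemma}\label{L:glue}
Let $0<\epsilon<1$, $Y=4^{1/\epsilon}$ and $L(x,y)=\log^+\bigl(|x-y|/(4Y)\bigr)$. There is a continuous plurisubharmonic function $P$ on $\C^2$ such that $0\le P\le2\log(1+|x|+|y|)$ and
\[
P=L\quad\text{if }|y|\le1,\qquad P\le\epsilon L\quad\text{if }|x|\le1.
\]
\end{lemma}

\begin{proof}
Put $Q=\log\bigl(|x|\,|y|^\epsilon/(8Y)\bigr)$, and define
\[
P=\max\{L,Q\}\quad\text{for }|y|<2Y,\qquad P=\max\{0,Q\}\quad\text{for }|y|>Y.
\]
If $Y<|y|<2Y$ and $L>0$, then $|x|>|x-y|/2$ and $|y|^\epsilon>4$, so $Q>L$. Hence the two definitions agree on the overlap, and $P$ is plurisubharmonic. The growth bound is clear.

If $|y|\le1$, then $|x|\le|x-y|+1\le8Ye^L$, so $Q\le L$ and $P=L$. If $|x|\le1$, then $L=0$ for $|y|<2Y$, so $P=\max\{0,Q\}$ for all $y$. In this case $|y|\le8Ye^L$, which gives $Q\le\epsilon L$.
\end{proof}

\begin{lemma}\label{L:pair}
Let $\Gamma_j,\Gamma_k$ be lifts of $\gamma_j,\gamma_k$, where $j\ne k$. Let $S$ be the set of points of $H$ that lie above one of them and below the other. If no point of $S$ lies over an active gap, then $W(S)\ge\pi/\kappa-2\pi$.
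\end{lemma}

\begin{proof}
Let $\Sigma_j$ be the domain between $\Gamma_j$ and $\Gamma_j+2\pi i$, and define $\Sigma_k$ in the same way. Each of them contains a lift of every gap.

We first show that $a_k-a_j$ is not constant. If it were, the paths would be disjoint, say with $\Gamma_k$ above $\Gamma_j$, and $S$ would be the domain between them. As $S$ cannot contain $\Sigma_j$, it is contained in $\Sigma_j$. The function $x_j$ would be bounded on $\partial S$, with $\log^+|x_j|=O(e^{\kappa\re\zeta})$ in $S$. By \eqref{carl} it would be bounded in $S$. But its limits along $\Gamma_j$ and $\Gamma_k$ would be $0$ and $a_k-a_j\ne0$, contrary to Lindel\"of's theorem.

Put $\Sigma=\Sigma_j\cup\Sigma_k$. Apart from points on the lifts of the two paths, the symmetric difference of $\Sigma_j$ and $\Sigma_k$ lies in $S\cup(S+2\pi i)$. Since $\theta_{\Sigma_j}=\theta_{\Sigma_k}=2\pi$, it follows that
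\begin{equation}\label{sect}
2\pi\le\theta_\Sigma\le\min\{4\pi,\ 2\pi+\theta_S\}.
\end{equation}
It also follows that $\log|f|\le Ke^{\kappa\re\zeta}$ on the symmetric difference.

Fix $0<\epsilon<1/24$. With $L$ and $P$ as in Lemma~\ref{L:glue}, write $\ell=L(x_j,x_k)$. This is a periodic function depending only on $a_k-a_j$. Define
\[
u=\begin{cases}
P(x_j,x_k)&\text{on }\Sigma_j\setminus\Sigma_k,\\
\ell&\text{on }\Sigma_j\cap\Sigma_k,\\
P(x_k,x_j)&\text{on }\Sigma_k\setminus\Sigma_j.
\end{cases}
\]
Near a point of $\Sigma_j\cap\partial\Sigma_k$ we have $|x_k|<1$, so the first two formulas agree there. The last two agree near $\Sigma_k\cap\partial\Sigma_j$ for the same reason. Thus $u$ is subharmonic in $\Sigma$. Let $B(t)$ be its supremum over $\Sigma\cap\{\re\zeta\le t\}$. By the growth bounds for $f$, $a_j$, $a_k$ and $P$,
\begin{equation}\label{Bup}
B(t)=O(e^{\kappa t}).
\end{equation}

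Each point of $\gamma_j\setminus\gamma_k$ outside the unit circle has a lift in $\Sigma_k$, and $u=\ell$ at that lift. The same holds with $j$ and $k$ exchanged, and $\ell=0$ on $\gamma_j\cap\gamma_k$. Hence
\begin{equation}\label{twin}
\ell(\zeta)\le B(\re\zeta)\quad\text{for all }\zeta\in H\text{ over }\gamma_j\cup\gamma_k.
\end{equation}
By Wiman's theorem $\ell$ is unbounded on $\gamma_j$, so $B(t)\to\infty$.

Next consider a point $\xi\in H\cap\partial\Sigma$. If it lies on both $\partial\Sigma_j$ and $\partial\Sigma_k$, then $|x_j|<1$ and $|x_k|<1$ near $\xi$, so $u=0$ there. If it lies on $\partial\Sigma_j$ only, then $u=P(x_j,x_k)\le\epsilon\ell$ near $\xi$, and similarly for $\partial\Sigma_k$. By \eqref{twin}, the boundary values of $u$ at $\xi$ are at most $\epsilon B(\re\xi)$. On the imaginary axis they are at most $B(1)$.

Put $I(t)=\pi\int_0^td\tau/\theta_\Sigma(\tau)$. By \eqref{sect}, $1/4\le I'\le1/2$. The maximum principle and \eqref{carl} now give
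\[
B(s)\le B(1)+\bigl(\epsilon+4e^{1+I(s)-I(t)}\bigr)B(t),\qquad t\ge s+2.
\]
Choose $s_0>1$ with $B(s_0)>2B(1)$, and define $s_m$ by $I(s_m)=I(s_0)+m\log(1/\epsilon)$. Then $2\le s_{m+1}-s_m\le4\log(1/\epsilon)$. Since $1+4e<12$, we obtain
\[
B(s_{m+1})\ge B(s_m)/(24\epsilon)\qquad\text{for all }m\ge0.
\]
Comparison with \eqref{Bup} yields
\[
\limsup_{t\to\infty}\frac{I(t)}t\le\kappa\,\frac{\log\epsilon}{\log(24\epsilon)}.
\]
The function $I$ does not depend on $\epsilon$, so this upper limit is at most $\kappa$. By the Cauchy--Schwarz inequality, $\pi t^2\le I(t)\int_0^t\theta_\Sigma$. Hence $W(\Sigma)\ge\pi/\kappa$, and \eqref{sect} completes the proof.
\end{proof}

Part (a) now follows. Disjoint paths form exactly $n$ gaps. The $p$ active gaps satisfy \eqref{wide}. Lemma~\ref{L:pair}, applied to the two sides of a lift, shows that every other gap has width at least $\pi/\kappa-2\pi$. Adding the widths, we get
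\[
\frac p\mu+(n-p)\Bigl(\frac1\kappa-2\Bigr)\le2,
\]
and $p\ge1$ gives (a).

For part (b) the paths need not have a fixed cyclic order, and we average over pairs as in Plotkin's bound for binary codes \cite{Pl}.

An active gap is unbounded, and its part outside any large circle has finitely many components. It therefore contains a simple locally polygonal path to $\infty$. Choose one such path in each active gap. The tails of these $p$ paths, after their last visits to a large circle, divide the exterior of the circle into $p$ sectors. Each $\gamma_j$ has a tail in one of the sectors.

Consider a sector containing the tails of $m\ge2$ paths. Lift it to a domain $V\subset H$, and let $\Gamma_j$ be the lifts of these paths whose tails lie in $V$. For two of them, let $S_{jk}$ be the set defined in Lemma~\ref{L:pair}. Whether $\zeta$ is above $\Gamma_j$ is decided by the parity of the number of crossings of $\Gamma_j$ with a vertical ray from $\zeta$. For large $\re\zeta$ this depends only on the tail, so $S_{jk}\setminus V$ is bounded.

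Every lift of an active gap contains an unbounded path outside $V$, so it is not contained in $S_{jk}$. Being connected and disjoint from $\Gamma_j\cup\Gamma_k$, it misses $S_{jk}$ altogether. Lemma~\ref{L:pair} therefore applies to all $\binom m2$ pairs.

A point that lies above $l$ of the $m$ lifts and below the others belongs to $l(m-l)\le m^2/4$ of the sets $S_{jk}$. Hence
\[
W\Bigl(V\cap\bigcup_{j<k}S_{jk}\Bigr)\ge\frac4{m^2}\binom m2\Bigl(\frac\pi\kappa-2\pi\Bigr)\ge\frac{2(m-1)}n\Bigl(\frac\pi\kappa-2\pi\Bigr).
\]
The set on the left projects injectively into its sector and misses the active gaps. The numbers $m-1$, summed over the sectors with $m\ge2$, total at least $(n-p)^+$. Adding all the widths, we obtain
\begin{equation}\label{total}
\frac p\mu+\frac{2(n-p)^+}n\Bigl(\frac1\kappa-2\Bigr)\le2.
\end{equation}
Since $p\ge1$ and $(p-1)+(n-p)^+\ge n-1$, this proves the inequality in (b). If $\lambda\le1/3$ and $\mu<n/2$, its left side exceeds $2/n+(n-1)\cdot2/n=2$, which is impossible.

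Finally, let $\lambda<1/3$ and take $\kappa<1/3$. If $\mu>n/2$, then \eqref{DCA} is immediate. If $\mu\le n/2$, then \eqref{total} forces $p\ge n$. The active gaps are disjoint, so $\sum_G1/\theta_G\ge p^2/(2\pi)$. The geometric mean of the $p$ inequalities \eqref{active} then gives $\log M(r,f)\ge c'r^{p/2}$ for all large $r$, with $c'>0$. This implies \eqref{DCA} and completes the proof of Theorem~\ref{T:bound}.

\end{document}
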